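\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem*{variant}{Variant}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\LL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rim}{rim}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1.}\par\nopagebreak\smallskip}
\title{Ahlfors currents are averages of entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Complex hyperbolicity, entire curve, Ahlfors current, mass transport}
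\subjclass[2020]{32Q45, 32U40, 37A30}

\begin{document}

\begin{abstract}
Duval's version of Brody's lemma finds an entire curve through any compact set charged by an Ahlfors current. We show that entire curves recover the whole current: it is an average of the currents of equidistributed entire curves lying in its support. Their area grows at most quadratically along a sequence of radii. An example shows that finite order cannot be required.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a compact connected complex manifold with a Hermitian metric of area form $\omega$. We write $D(c,r)$ for a disc in $\C$, with $D_r=D(0,r)$ and $D=D_1$. Areas and lengths are counted with multiplicity. For an entire curve, that is, a nonconstant holomorphic map $f:\C\to X$, put $a_f(r)=\area f(D_r)$.

Brody's lemma \cite{Br} extracts from a divergent sequence of discs an entire curve with $a_f(r)=O(r^2)$, but does not say where it lies. Duval located an entire curve by means of \emph{Ahlfors currents}. These are the limits $T=\lim[\Delta_n]/\area\Delta_n$, where the $\Delta_n$ are holomorphic discs with $\length\partial\Delta_n=o(\area\Delta_n)$. We denote by $\|T\|$ the probability measure $T\wedge\omega$.

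\begin{theorem}[Duval \cite{D1}]
If $T$ is an Ahlfors current and $K$ is a compact set with $\|T\|(K)>0$, some entire curve in $\supp T$ has positive area in $K$.
\end{theorem}

This does not tell how much of the curve lies in $K$, nor whether its currents resemble $T$. To answer these questions we use the following terms.

\medskip\noindent\textbf{Definition.}
An entire curve $f$ is \emph{equidistributed} if $[f(D_r)]/a_f(r)$ has a limit $T_f$ as $r\to\infty$, with no exceptional radii. Its \emph{density} in a Borel set $K$ is $\lim_{r\to\infty}\area(f(D_r)\cap K)/a_f(r)$, when this limit exists.

\medskip
By Ahlfors' lemma (see \cite{D2}), $\length f(\partial D_r)=o(a_f(r))$ along a sequence of radii tending to infinity. So $T_f$ is an Ahlfors current. It is the only Ahlfors or Nevanlinna current of $f$, whereas a general entire curve may have many \cite{HX}.

We need not restrict ourselves to discs. A \emph{compact curve} $\Sigma$ will be a holomorphic map to $X$ from a compact Riemann surface, possibly disconnected and possibly with boundary, the map being smooth up to the boundary. Its genus is the sum of the genera of the components. Our main result is the following.

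\begin{theorem}
Let $T=\lim[\Sigma_n]/\area\Sigma_n$, where the $\Sigma_n$ are compact curves with
\[
\length\partial\Sigma_n+\genus\Sigma_n=o(\area\Sigma_n).
\]
For instance, $T$ may be any Ahlfors current. Then there is a probability measure $\nu$ on the space of entire curves such that:

\textup{i)} almost every $f$ lies in $\supp T$ and is equidistributed, and
\[
T=\int T_f\,d\nu(f);
\]

\textup{ii)} for each Borel set $K\subset X$, almost every $f$ has density $\|T_f\|(K)$ in $K$;

\textup{iii)} almost every $f$ satisfies $\liminf_{r\to\infty}a_f(r)/r^2<\infty$.
\end{theorem}

The mean density in $K$ is therefore $\|T\|(K)$. In particular, \emph{for every Borel set $K$, some entire curve in $\supp T$ satisfies \textup{iii)} and has density at least $\|T\|(K)$ in $K$.}

\medskip
These conclusions are sharp. On $\PP^1$ there is only one Ahlfors current, so no density in a compact set $K$ exceeds $\|T\|(K)$. A single curve does not suffice in i): in the product of $\PP^1$ with a curve of genus two, take for $\Sigma_n$ the union of two rational fibres. On a flat torus $a_f(r)/r^2$ is nondecreasing, so $r^2$ cannot be lowered in iii). Finally, the lower limit cannot be replaced by an upper limit, whatever the exponent. Winkelmann had shown that bounded derivative is too much to ask (see \cite{W,D2}). In Section 4 we construct an Ahlfors current in $\PP^3$ charging a compact set in which no entire curve of finite order has positive area.

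\medskip
Duval's theorem has been complemented in several directions. McQuillan \cite{McQ} adapted it to Nevanlinna currents. Cattalani \cite{Ca} proved that the Ahlfors currents of $X$ form a compact convex set, and that this set contains the limits of closed curves with $\genus=o(\area)$. Liu, Yang and You \cite{LYY} proved that curves of genus zero with $\length=o(\area)$ force the existence of an entire curve, however many boundary components they have. These two papers also treat almost complex manifolds, which we do not. Chen, Forn\ae ss and Xie \cite{CFX} showed that if $X$ has a Runge property for discs, then one entire curve generates all Ahlfors currents, along different sequences of radii. To our knowledge, neither the decomposition i) nor the density bound was known.

\medskip
The proof goes as follows. Brody rescales at a point where the derivative is essentially largest. We rescale at a random point, chosen according to area. The limit is a random map on $\C$ or on a punctured plane, which are also the two cases of \cite{D1}. The base point remains typical in the limit, in the sense of a mass transport identity. From this identity we derive an ergodic theorem for the discs $D_r$, and this gives i) and ii).

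Random base points and Lemma 3 come from the work of Benjamini and Schramm on planar graphs \cite{BS}, which Gill and Rohde \cite{GR} applied to Riemann surfaces. See \cite{AL} for mass transport. The random dyadic grid is used as by Gwynne, Miller and Sheffield \cite{GMS}. Our ergodic theorem follows the plan of Hochman's \cite{Ho}: a maximal inequality, then a bound on the mass near circles. It needs its own proof because our curves have no preferred scale. The averaging that removes the genus is the one used in \cite{Ca} for closed curves.

\medskip
We give three consequences. The first describes all Ahlfors currents.

\begin{corollary}
The Ahlfors currents are exactly the averages of currents $T_f$ of equidistributed entire curves. Every extreme point $T$ of the set of Ahlfors currents is the current of a single such curve, which lies in $\supp T$ and satisfies \textup{iii)}.
\end{corollary}

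Indeed, this set is compact and convex by \cite{Ca}. So it contains the averages of its elements, and an extreme point is an average only in the trivial way.

\begin{corollary}
Let $T$ be an Ahlfors current and $Y$ an analytic subset of $X$. Then $\one_YT$ and $\one_{X\setminus Y}T$ are multiples of Ahlfors currents. The first is an integral of currents of entire curves contained in $Y$.
\end{corollary}

An entire curve either lies in $Y$ or has zero area there. By ii), $\|T_f\|(Y)$ is almost surely $1$ in the first case and $0$ in the second. It remains to split $\nu$ accordingly.

The last consequence is a localized isoperimetric inequality. For $K$ compact, let $\theta(K)$ be the supremum of the densities of entire curves in $K$, or $0$ if there are none.

\begin{corollary}
For every $\eps>0$ there is a constant $C$ such that all compact curves satisfy
\[
\area(\Sigma\cap K)\le(\theta(K)+\eps)\area\Sigma+C(\length\partial\Sigma+\genus\Sigma).
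\]
\end{corollary}

Curves violating this with $C=n$ would give a current $T$ as in the theorem with $\|T\|(K)\ge\theta(K)+\eps$, hence a density exceeding $\theta(K)$. By Ahlfors' lemma, no smaller nonnegative number can replace $\theta(K)$. For $K=X$ hyperbolic we recover the linear inequalities of \cite{D1} for discs, of \cite{LYY} for genus zero, and of Demailly \cite{De} for closed curves.

\section{Preliminaries}

Integrals over plane sets are taken for Lebesgue measure unless another is indicated. If $B$ is a disc or a square, $tB$ is its dilate by $t$ about its centre. In this section and the next, $C$ denotes constants depending only on $(X,\omega)$.

A \emph{piece} is a map $f$ to $X$, holomorphic near the closure of a bounded open set $\Omega\subset\C$ with piecewise smooth boundary. The set $\Omega$ need not be connected. A piece defines two measures on $\C$: its area $\mu$, of density $\one_\Omega|f'|^2$, and its boundary length $\lambda=|f'||dz|$ on $\partial\Omega$.

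\step{An isoperimetric inequality}

\begin{lemma}
Let $\psi:\overline\Omega\to[0,1]$ be Lipschitz. If $h$ is a holomorphic function near $\supp\psi$, then
\begin{equation}\label{sob}
4\pi\int_\Omega\psi^2|h'|^2\le\Big(\int_\Omega|\nabla\psi||h'|+\int_{\partial\Omega}\psi|dh|\Big)^2 .
\end{equation}
There is $\eps_0\in(0,1)$, depending only on $(X,\omega)$, such that for any piece, if $W=\{\psi>0\}$ has $\mu(W)\le\eps_0$, then
\begin{equation}\label{iso}
\int\psi^2d\mu\le C\Big(\mu(W)\int_\Omega|\nabla\psi|^2+\lambda(W)^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $N(w)=\sum_{h(z)=w}\psi(z)$. For a test $1$-form $\alpha$, Stokes' formula gives
\[
\int N\,d\alpha=\int_{\partial\Omega}\psi\,h^*\alpha-\int_\Omega d\psi\wedge h^*\alpha .
\]
So the total variation $\|\nabla N\|$ is at most the bracket in \eqref{sob}. Also $\int\psi^2|h'|^2\le\int N^2$. Thus \eqref{sob} follows from the sharp Sobolev inequality $4\pi\int N^2\le\|\nabla N\|^2$.

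Take a finite partition of unity $(\chi_j)$ subordinate to charts of $X$. Apply \eqref{sob} to $\psi\,\chi_j(f)$ and to the coordinates of $f$. This gives
\[
\|\psi\|_{L^2(\mu)}\le C\Big(\int_\Omega|\nabla\psi||f'|+\int\psi\,d\mu+\lambda(W)\Big).
\]
The middle integral is at most $\sqrt{\eps_0}\,\|\psi\|_{L^2(\mu)}$ and is absorbed on the left. Cauchy--Schwarz applied to the first integral gives \eqref{iso}.
\end{proof}

\step{Compactness}

Our domains may have many holes, so we use convergence in measure. Embed the unit tangent bundle of $X$ in the unit sphere of some $\R^m$. Extend this by homogeneity to $\Phi:TX\to\R^m$, so that $|\Phi(v)|=|v|$. We encode a holomorphic map $f$ by the function $V_f=\Phi(f')$, extended by $0$ outside the domain. It belongs to the Polish space $\LL$ of measurable maps $\C\to\R^m$, with local convergence in measure.

\begin{lemma}
If $\eps_0$ is small enough, the following holds. Let $(\Omega_n,g_n)$ be pieces with $\mu_n(D_4)\le\eps_0$ and $\lambda_n(D_4)\to0$. Then a subsequence of $V_{g_n}$ converges in $L^2_{\rm loc}(D_2)$ to $V_g$, where $g:D_2\to X$ is holomorphic, possibly constant.
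\end{lemma}

\begin{proof}
We first reduce to charts. By the length--area argument, choose a generic $r_n\in(2,4)$ such that $g_n(\Omega_n\cap\partial D_{r_n})$ has length at most $C\sqrt{\eps_0}$. Replace $\Omega_n$ by $\Omega_n\cap D_{r_n}$. Fix finitely many charts $\kappa_j$ whose images contain the closed ball of radius $3$, and such that the sets $\{|\kappa_j|<1\}$ cover $X$.

Let $S$ be a component of $\Omega_n$. Take $z_0\in S$ and $j$ with $|\kappa_jg_n(z_0)|<1$. By the coarea formula there is a generic $s\in(2,3)$ such that the image of $S\cap\{|\kappa_jg_n|=s\}$ has length at most $C\eps_0$. Let $S'$ be the component of $S\cap\{|\kappa_jg_n|<s\}$ containing $z_0$. For large $n$ the image of $\partial S'$ has length at most $C\sqrt{\eps_0}$. If $h$ is a coordinate of $\kappa_jg_n$, the open mapping theorem shows that every value of $\operatorname{Re}h$ on $S'$ is also taken on $\partial S'$, and likewise for $\operatorname{Im}h$. Hence the connected set $\kappa_jg_n(S')$ has diameter at most $C\sqrt{\eps_0}<1$. It stays away from the sphere of radius $s$, so $S'=S$. Grouping the components, we split $\Omega_n$ into disjoint open sets $\Omega_n^j$ on which $h_n=\kappa_jg_n$ is defined and bounded by $3$.

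We now use the following fact. If $u_n$ is bounded in $L^1(D_2)$ and $\partial_{\bar z}u_n$ is a measure of mass tending to $0$, then a subsequence converges in $L^1_{\rm loc}$ to a holomorphic function. To see it, subtract the Cauchy transform of $\partial_{\bar z}u_n$ and apply Montel's theorem.

On $D_2$, the mass of $\partial_{\bar z}(\one_{\Omega_n^j}h_n')$ is at most $C\lambda_n(D_4)$. So we may assume that $\one_{\Omega_n^j}h_n'$ tends to a holomorphic map $w^j$. If $w^j=0$, the convergence holds in $L^2_{\rm loc}$ by \eqref{sob}. If this is so for all $j$, we take $g$ constant.

Otherwise some $w=w^j$ is nonzero almost everywhere. Then $\one_{\Omega_n^j}\to1$ in measure on $D_2$, and the other $w^i$ vanish. The fact also applies to $\one_{\Omega_n^j}h_n\otimes h_n'$. Taking quotients, we see that $h_n$ converges in measure to a map $H$ which is meromorphic and bounded, hence holomorphic.

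It remains to prove that $H'=w$ and that no area is lost. Compose $h_n,H,w$ with a linear form that does not annihilate $w$, keeping the same names. Such forms span the dual space, so this scalar case suffices. As distributions,
\[
\one_{\Omega_n^j}|h_n'|^2=\partial_{\bar z}\big(\one_{\Omega_n^j}\overline{h_n}\,h_n'\big)+o(1)\longrightarrow\overline{H'}\,w .
\]
Fatou's lemma gives $\overline{H'}w\ge|w|^2$. On the other hand, for $\psi$ compactly supported in $D_2$, \eqref{sob} gives in the limit
\[
4\pi\int\psi^2\,\overline{H'}w\le\Big(\int|\nabla\psi||w|\Big)^2 .
\]
Let $\psi$ tend to the indicator of a disc, then shrink the disc to a point. We get $\overline{H'}w\le|w|^2$. So $H'=w$ and the local $L^2$ norms converge, which gives convergence in $L^2_{\rm loc}$. Take $g=\kappa_j^{-1}H$.
\end{proof}

We fix $\eps_0$ from now on. For a finite measure $\tau$, a square $Q$ of centre $c$ and side $\ell$, and $R\ge1$, put
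\[
m_R(\tau,Q)=\inf_{q\in\C}\tau\big(D(c,R\ell)\setminus D(q,\ell/R)\big).
\]
Let $Q_0$ be the square of side $1$ centred at $0$.

\begin{variant}
Let $(\Omega_n,g_n)$ be pieces and $\tau_n\ge\mu_n+t_n\lambda_n$ finite measures, where $t_n\to\infty$. Suppose that $\tau_n(D_4)\le\eps_0$, that $\inf_n\mu_n(Q_0)>0$, and that $\sup_nm_R(\tau_n,Q_0)<\infty$ for every integer $R\geq 1$. Then a subsequence of $V_{g_n}$ converges in $\LL$ and in $L^2(Q_0)$ to $V_g$, where $g$ is nonconstant and holomorphic on $\C$ minus at most one point.
\end{variant}

\begin{proof}
Extract so that, for each $R$, nearly optimal points $q$ converge to some $q_R\in\C\cup\{\infty\}$. If $\tau_n$ is unbounded on every neighbourhood of $z$, then $|z-q_R|\le1/R$ for all $R>|z|$. So there is at most one such point $p$.

Extract again so that $\tau_n$ converges vaguely off $p$. The atoms of mass at least $\eps_0$ of the limit form a closed discrete subset $Z$ of $\C\setminus\{p\}$. Lemma 2 applies near each point outside $Z\cup\{p\}$, and also on $D_4$. A diagonal subsequence thus converges in $\LL$ and in $L^2(Q_0)$, and the limit is nonzero. By connectedness all the local limit maps are nonconstant. They are then determined by the limit in $\LL$, so they glue to a map $g$. It has finite area near each point of $Z$. It therefore extends holomorphically across $Z$, by the removable singularity theorem (see \cite{D2}).
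\end{proof}

\step{Counting and covering}

The next lemma is a version for measures of \cite[Lemma 2.3]{BS}.

\begin{lemma}
At most $C_R\,\tau(\C)/s$ dyadic squares satisfy $m_R(\tau,Q)\ge s$, where $C_R$ depends only on $R$.
\end{lemma}

\begin{proof}
Take finitely many such squares. For each, cover $D(c,R\ell)$ by $O_R(1)$ dyadic squares of side in $(\ell/20R,\ell/10R]$. One of them has mass at least $s/C_R$. Taking its centre for $q$, we find a second one of mass at least $s/C_R$, at distance at least $\ell/2R$ from the first. Among all the small squares so chosen, those minimal for inclusion are disjoint. Pick a point in each of these. We obtain a set $Z$ of at most $C_R\tau(\C)/s$ points. For each $Q$, it has two points in $D(c,2R\ell)$ at distance at least $\ell/2R$ from each other.

Order $Z$ so that each $z_j$ is as far as possible from $\{z_1,\dots,z_{j-1}\}$. Call this distance $d_j$, with $d_1=\infty$. It is nonincreasing in $j$. Every point of $Z$ is at distance less than $\ell/4R$ from some $z_j$ with $d_j\ge\ell/4R$. The two points attached to $Q$ give two distinct indices. The larger one satisfies
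\[
\ell/4R\le d_j\le5R\ell,\qquad|z_j-c|\le3R\ell .
\]
For a given $j$, only $O_R(1)$ dyadic squares meet these conditions.
\end{proof}

We shall also use the Besicovitch--Morse covering theorem (\cite{Mo}, see \cite[Chapter I]{Gu}), in the following form. \emph{There is an absolute constant $c_0\in(0,1)$ with this property. Let $\mu$ have a locally integrable density on $\C$, and let $S$ be a bounded Borel set. Suppose each $y\in S$ is given a disc $B_y$ with $y\in\frac12B_y$, the radii being bounded. Then finitely many disjoint discs $B_y$ have total mass at least $c_0\mu(S)$.}

\section{Proof of the theorem, the random curve}

Let $G$ be the group of maps $z\mapsto b+tz$ with $b\in\C$ and $t>0$. A \emph{transport} is a Borel function $F(f,x,y)\ge0$ of a curve and two points such that $F(f\circ A,x,y)=F(f,Ax,Ay)$ for all $A\in G$. We write $\mu_f$ for the area measure of $f$ and $\E$ for expectation. This section proves the following.

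\begin{proposition}
There is a random entire curve $f$ with $|f'(0)|=1$ such that, for every continuous $2$-form $\alpha$ and every transport $F$,
\begin{gather}
\E\,\alpha\big(f'(0),if'(0)\big)=\langle T,\alpha\rangle,\label{mean}\\
\E\int F(f,0,y)\,d\mu_f(y)=\E\int F(f,y,0)\,d\mu_f(y).\label{mtp}
\end{gather}
\end{proposition}

Its law will be the measure $\nu$.

\step{Reduction to pieces}

Shrinking $\Sigma_n$ slightly, we may assume that the map is holomorphic across the boundary. We also delete a tiny disc from each sphere. The components of genus zero are then pieces.

A component $S$ of genus $\gamma\ge1$ embeds in a closed surface $\hat S$ of the same genus. Give $\hat S$ its hyperbolic metric, or a flat metric of area $1$ if $\gamma=1$. Its universal cover is a plane domain. For $\zeta$ in a fundamental domain, intersect the preimage of $S$ with the metric disc of centre $\zeta$ and radius $1$. For almost every $\zeta$ this defines a piece $S_\zeta$. Let $\beta$ and $\beta'$ be the area and the perimeter of the metric disc. If $f$ denotes the map, Fubini's theorem gives
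\[
\int[S_\zeta]\,d\zeta=\beta[S],\qquad
\int\length\partial S_\zeta\,d\zeta=\beta\length\partial S+\beta'\int_S|df| ,
\]
with norms and integrals taken in the metric of $\hat S$. The last integral is at most $C\sqrt{\gamma\area S}$.

Summing over components, $[\Sigma_n]$ is an integral of pieces. Their integrated boundary length is at most $\length\partial\Sigma_n+C\sqrt{\genus\Sigma_n\cdot\area\Sigma_n}$, which is $o(\area\Sigma_n)$. By the law of large numbers we can approximate this integral and this length, up to a common factor, by finite sums. Translate the domains in such a sum so that their closures are disjoint. We obtain pieces $(\Omega_n,f_n)$, of area $a_n$ and boundary length $l_n$, with
\[
l_n=o(a_n),\qquad[f_n(\Omega_n)]/a_n\to T .
\]
Inequality \eqref{iso} with $\psi=1$ shows that $a_n>\eps_0$ for large $n$. We discard the other indices, and those with $l_n>a_n$.

\step{Construction of the squares}

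Choose $t_n\ge1$ tending to infinity with $t_nl_n\le a_n$, and put $\sigma_n=\mu_n+t_n\lambda_n$. Call a disc \emph{heavy} if its $\sigma_n$-mass exceeds $\eps_0$. Since $\sigma_n$ has no atoms, the radii of heavy discs are bounded below. Choose disjoint heavy discs one after another, each of radius at most twice the infimum of the radii still available. This stops after at most $2a_n/\eps_0$ steps. Let $P_n$ be the nonempty set of their centres. Any heavy disc $B$ meets a chosen disc of at most twice its radius, so $3B$ meets $P_n$. Put
\[
\tau_n=\sigma_n+\sum_{p\in P_n}\delta_p,\qquad\text{so that }\ \tau_n(\C)\le Ca_n .
\]

The \emph{Whitney squares} are the maximal dyadic squares, of centre $c$ and side $\ell$, such that $d(c,P_n)\ge12\ell$. They partition $\C\setminus P_n$ and satisfy
\[
12\ell\le d(c,P_n)<25\ell,\qquad\tau_n(D(c,4\ell))\le\eps_0 .
\]
Pick one at random, giving $Q$ the probability $\mu_n(Q)/a_n$. This probability is at most $\eps_0/a_n$. So by Lemma 3, for each $R$, the random variables $m_R(\tau_n,Q)$ form a tight sequence. We now show the same for $1/\mu_n(Q)$.

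\step{Necks carry little area}

Let $L\ge4$ and $R=e^{4L}$. Call a Whitney square \emph{thin} if $m_R(\tau_n,Q)<\eps_0$. We claim that the thin squares have total $\mu_n$-mass at most $C(a_n/L+l_n)$.

Let $Q$ be thin, and choose $q$ with $\tau_n(D(c,R\ell)\setminus D(q,\ell/R))<\eps_0$. The nonempty set $P_n\cap D(c,R\ell)$ lies in $D(q,\ell/R)$, so $|q-c|\le26\ell$. The annulus
\[
U=\{2\ell/R<|z-q|<R\ell/3\}
\]
contains $Q$ and has $\tau_n$-mass less than $\eps_0$. On its closure,
\[
\tfrac12|z-q|\le d(z,P_n)\le\tfrac32|z-q| .
\]
Put $u=L^{-1}\log d(\cdot,P_n)$, and let $j$ be the integer part of $L^{-1}\log\ell$. Then $j\le u\le j+2$ on $Q$. Let $W$ be the component of $\{j-1<u<j+3\}$ containing $Q$. On $W$ we have $\ell e^{-2L}<d(z,P_n)<\ell e^{3L}$. So $W$ misses $\partial U$, and $W\subset U$.

Let $\psi=\min(1,u-j+1,j+3-u)$ on $W$ and $\psi=0$ elsewhere. Then
\[
\int|\nabla\psi|^2\le\frac4{L^2}\int_U\frac1{|z-q|^2}\le\frac CL .
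\]
Since $\lambda_n(W)\le1$, inequality \eqref{iso} gives
\[
\mu_n\big(W\cap\{j\le u\le j+2\}\big)\le C\big(\mu_n(W)/L+\lambda_n(W)\big).
\]
Sum over the distinct pairs $(j,W)$ that occur. Each point lies in at most four of them, and the claim follows.

By Lemma 3, at most $CC_Ra_n$ Whitney squares are not thin. So the probability that $\mu_n(Q)<\delta$ is at most $C(1/L+l_n/a_n+C_R\delta)$. Taking $L$ large and then $\delta$ small proves the tightness of $1/\mu_n(Q)$.

\step{Passage to the limit}

Let $V_n\in\LL$ encode the random piece $z\mapsto f_n(c+\ell z)$. Consider the triple
\[
\Big(\frac{V_n}{1+|V_n|},\ \frac1{\mu_n(Q)},\ \big(m_R(\tau_n,Q)\big)_{R=1,2,\dots}\Big).
\]
Its first entry lies in the unit ball of $L^\infty$, which is compact and metrizable in the weak-$*$ topology. So the triples are tight. By the theorems of Prokhorov and Skorokhod we may assume, after extraction, that they converge almost surely.

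The Variant then applies almost surely to every subsequence, and the first entry identifies the limit. Hence $V_n\to V_g$ almost surely, in $\LL$ and in $L^2(Q_0)$. Here $g$ is nonconstant and holomorphic on $\C$ minus at most one point. We extend $g$ across that point whenever possible. The map $g\mapsto V_g$ is Borel and injective, so $g$ is a random variable by the Lusin--Souslin theorem.

The group $G$ acts continuously on $\LL$ by $V\cdot A=t\,V\circ A$, where $A(z)=b+tz$. Thus $V_{f\circ A}=V_f\cdot A$. When $V(x)\ne0$, put $A^V_x(z)=x+z/|V(x)|$ and $V^x=V\cdot A_x^V$. This is Brody's reparametrization at $x$.

Given $V_n$, choose $x\in Q_0$ with density proportional to $|V_n|^2$. Let $\nu_n$ be the law of $V_n^x$. It is also the law of $V_{f_n}^x$ when $x$ has law $\mu_n/a_n$. Define $\nu_\infty$ in the same way from $V_g$. Convergence in $\LL$ and in $L^2(Q_0)$ shows that the pair $(V_n^x,V_n(x)/|V_n(x)|)$ converges in law to the corresponding pair for $V_g$. So $\nu_n\to\nu_\infty$, and $\nu_\infty$ is the law of a random map, again written $g$, with $|g'(0)|=1$. Moreover the law of $g'(0)$ is the limit of the laws of $f_n'/|f_n'|$ under $\mu_n/a_n$. This is \eqref{mean} for $g$.

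\step{Mass transport}

For a probability measure $\rho$ on $\LL$, let $\Theta(\rho)$ be the image of $|V(y)|^2\,dy\,d\rho(V)$ under $(V,y)\mapsto(V,A_y^V)\in\LL\times G$. Consider the continuous involution $I(V,A)=(V\cdot A,A^{-1})$.

With $V=V_{f_n}$, the measure $\Theta(\nu_n)$ is the image of $\mu_n\otimes\mu_n/a_n$ under
\[
(x,y)\mapsto\big(V\cdot A_x^V,\ (A_x^V)^{-1}A_y^V\big).
\]
The involution exchanges $x$ and $y$, so it preserves $\Theta(\nu_n)$.

Let $\Psi(V,A)$ be bounded and continuous, and zero for $A$ outside a compact set. Then $\Psi\circ I$ is of the same kind. The function $V\mapsto\int\Psi(V,A_y^V)|V(y)|^2dy$ is bounded and continuous on $\LL$, by dominated convergence, since only bounded values of $y$ and of $\log|V(y)|$ contribute. It follows that $I$ preserves $\Theta(\nu_\infty)$. Integrating $F(g,0,A(0))$ against this measure gives \eqref{mtp} for $g$.

\step{Removal of the puncture}

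If $g$ is entire, put $f=g$. If it has a singular point $p$, then $p\neq 0$. Put $\tilde g(u)=g(p+e^u)$, and let $f$ be Brody's reparametrization of $\tilde g$ at $\log(-p)$. The unit vectors $f'(0)$ and $g'(0)$ span the same complex line, so \eqref{mean} is preserved.

Let $F$ be a transport on entire curves. Extend it to punctured ones by
\[
F(g,x,y)=\sum_{k\in\mathbf Z}F\big(\tilde g,\log(x-p),\log(y-p)+2\pi ik\big).
\]
Since $\tilde g$ is periodic, the branches of the logarithm do not matter, and the sum may equally be taken in the first point. Composing $g$ with an element of $G$ only translates $\tilde g$, so the extension is a transport. Each integral in \eqref{mtp} has the same value for $g$ as for $f$. This proves the proposition.

\section{Proof of the theorem, equidistribution}

Write $\mu=\mu_f$. An \emph{observable} is a bounded Borel function $\phi(f,x)$ with $\phi(f\circ A,x)=\phi(f,Ax)$ for $A\in G$. We write $\E\phi$ for $\E\,\phi(f,0)$, and $\langle\phi\rangle_r$ for the $\mu$-average of $\phi(f,\cdot)$ on $D_r$.

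\begin{proposition}
For every observable $\phi$, the averages $\langle\phi\rangle_r$ converge almost surely as $r\to\infty$, and the limit has expectation $\E\phi$. Moreover \textup{iii)} holds.
\end{proposition}

Only \eqref{mtp} will be used, and it survives conditioning on a $G$-invariant event. On the event $\mu(\C)<\infty$, convergence and iii) are obvious. The expectation is then given by \eqref{mtp} with $F=\phi(f,y)/\mu(\C)$, for $\phi\geq0$. So we assume $\mu(\C)=\infty$ in the proof.

\step{Cells}

Take a random dyadic grid independent of $f$, built as follows. Choose $t$ uniformly in $[0,1)$. Place a square $Q^0$ of side $2^t$ so that $0$ is uniformly distributed in it. Choose its successive parents $Q^1,Q^2,\dots$ uniformly among the four possibilities, and subdivide them dyadically. The law of this grid is $G$-invariant (see \cite{GMS}). So \eqref{mtp} also holds for transports that depend on the grid, as one sees by integrating the grid out. From now on observables may depend on it too.

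The probability that $D_r\not\subset Q^j$ is at most $4r2^{-j}$. By Borel--Cantelli, almost surely
\begin{equation}\label{deep}
D_{2^{j/2}}\subset Q^j\quad\text{for all large }j .
\end{equation}

For $s>0$, the \emph{cell} $Q_s(x)$ is the largest square of the grid that contains $x$ and has $\mu$-mass at most $s$. The cells partition $\C$, and $Q_s(x)$ exhausts $\C$ as $s\to\infty$. Let $\Pi_s\phi(x)$ be the $\mu$-average of $\phi$ on $Q_s(x)$. The transport $\one_{Q_s(x)}(y)\phi(y)/\mu(Q_s(x))$ gives, first for $\phi\geq0$ and then by linearity,
\begin{equation}\label{cell}
\E\,\Pi_s\phi=\E\phi .
\end{equation}
For $s\le s'$ it follows that $\E(\Pi_s\phi-\Pi_{s'}\phi)^2=\E(\Pi_s\phi)^2-\E(\Pi_{s'}\phi)^2$. So $\Pi_s\phi$ converges in $L^2$ as $s\to\infty$. Represent the limit by $\bar\phi=\limsup\Pi_{s_k}\phi$, along an almost surely convergent subsequence. Then $\E\bar\phi=\E\phi$. Also $\bar\phi$ does not depend on $x$, because any two points eventually share a cell.

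\step{The maximal inequality}

For $\phi\ge0$ and $t>0$ we have
\begin{equation}\label{max}
\operatorname{Prob}\Big(\sup_r\langle\phi\rangle_r>t\Big)\le\frac{\E\phi}{c_0t}.
\end{equation}
Indeed, let $S$ be the set of points $x$ that are centres of a disc contained in $Q_s(x)$ on which the average of $\phi$ exceeds $t$. The covering theorem, applied in each cell, gives $\Pi_s\one_S\le\Pi_s\phi/(c_0t)$. Apply \eqref{cell} and let $s\to\infty$.

\step{Rims}

To compare discs with cells we must bound the mass near a circle. Fix $M>0$, and define the \emph{rim} of a disc $B$ by
\[
\rim B=\big\{y\in B:\ \mu\big(D(y,d(y,\partial B))\big)<M\big\}.
\]

\begin{lemma}
Almost surely, $\mu(\rim D_r)/\mu(D_r)\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
We begin with a remark on transversality. Let $b$ be a disc, and $\Gamma$ a circle of at least the same radius that meets $\frac12b$. Then $\Gamma\cap\partial b$ consists of two points, and for all $z$
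\begin{equation}\label{transv}
d(z,\Gamma\cap\partial b)\le C_0\big(d(z,\Gamma)+d(z,\partial b)\big)
\end{equation}
with $C_0$ absolute. Indeed, for $b=D$ these circles lie in a compact family of circles and lines, all transverse to $\partial D$. Put $\Lambda=8C_0+5$.

Call a disc $B$ \emph{bad} if $\mu(\rim B)>\eps\mu(B)$. If the lemma fails, then for some $\eps\in(0,1)$ the following event has positive probability: every compact set lies in $\frac14B$ for some bad disc $B$. This event is $G$-invariant, and we condition on it. Fix an integer $k>128/(c_0\eps)^2$ and put $\delta=c_0\eps/4$. We shall find $k$ families of bad discs whose rims are too nearly disjoint to fit in one cell.

\smallskip
\emph{Choice of the levels.} A disc of \emph{level $i$ marked at $y$} is a bad disc $b$, of radius $r$, relatively compact in the interior of $Q_s(y)$, such that
\[
y\in\tfrac14b,\qquad\mu(D(y,r/4))>N_i,\qquad\mu(\Lambda b)<N_i' .
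\]
Here $N_1=M$ and $N_{i+1}=4N_i'/\eps$. All the conditions are open in $b$, so the events involved are Borel. Call $y$ \emph{good} if it is the mark of a disc of each level $1,\dots,k+1$. Choose $N_1',\dots,N_{k+1}'$ in turn, with $N_i'>N_i$, and then $s$, so large that $0$ is good with probability greater than $1-\delta$. By \eqref{cell} there are a curve, a grid and a cell $Q$ in which the good points have mass greater than $(1-\delta)\mu(Q)$. We fix them.

\smallskip
\emph{Choice of the families.} The covering theorem gives a finite family $\F$ of disjoint discs of level $k+1$ in $Q$, of total mass at least $c_0(1-\delta)\mu(Q)$. Let $S$ be the set of good points in their rims. Then
\[
\mu(S)\ge\big(\eps c_0(1-\delta)-\delta\big)\mu(Q)\ge\delta\mu(Q).
\]
For each $i\le k$, take a finite family $\F_i$ of disjoint discs of level $i$ marked at points of $S$, of total mass at least $c_0\delta\mu(Q)$.

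The \emph{owner} of $b\in\F_i$ is the disc $B\in\F$ containing its mark $y$. Since $y\in\rim B$ and $\mu(D(y,r/4))>M$, the circle $\partial B$ meets $\frac12b$. No disc of $\F$ is contained in $\Lambda b$, because its mass is too large. In particular $B$ has a larger radius than $b$, and \eqref{transv} applies to $\Gamma=\partial B$.

\smallskip
\emph{Discs with the same owner.} Let $b\in\F_j$ have owner $B$. Obtain $b^*$ from $\rim b$ by removing all the discs $b'\in\F_i$, $i<j$, with owner $B$. By construction, the sets $b^*$ with a given owner are disjoint.

Suppose such a disc $b'$, of radius $r'$, meets $\rim b$. Since $\mu(b')>M$, its centre is within $3r'$ of $\partial b$. It is also within $r'$ of $\partial B$. By \eqref{transv} it is within $4C_0r'$ of one of the two points of $\partial b\cap\partial B$. The discs attached in this way to one point all lie in $\Lambda b'$, where $b'$ is the largest of them. So we have removed a mass at most $2N_{j-1}'=\eps N_j/2$, and nothing if $j=1$. Hence $\mu(b^*)\ge\eps\mu(b)/2$.

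\smallskip
\emph{Discs with different owners.} Consider the discs of $\F_1\cup\dots\cup\F_k$ containing a point $z$. Let $b$ be the largest, of radius $r$. Their owners all meet $D(z,2r)$, and none is contained in $D(z,4r)\subset\Lambda b$. So each owner has radius greater than $r$, and contains a disc of radius $r$ inside $D(z,4r)$. The owners being disjoint, there are at most $16$ of them.

Thus every point lies in at most $16$ of the sets $b^*$, and
\[
16\,\mu(Q)\ge\sum_b\mu(b^*)\ge k\,\frac\eps2\,c_0\delta\,\mu(Q).
\]
This contradicts the choice of $k$.
\end{proof}

\step{Convergence of the averages}

Let $|\phi|\le1$. The integral of $\phi-\Pi_s\phi$ against $\mu$ vanishes on each cell. If $y\in D_r$ and $Q_s(y)\not\subset D_r$, then $y$ lies in $\rim D_r$ or in the set
\[
H=\big\{y:\ \mu\big(D(y,\operatorname{diam}Q_s(y))\big)\ge M\big\}.
\]
By Lemma 4, almost surely
\[
\limsup_{r\to\infty}\big|\langle\phi\rangle_r-\bar\phi\big|
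\le\sup_r\big\langle\,|\Pi_s\phi-\bar\phi|+2\cdot\one_H\big\rangle_r .
\]
The observable on the right has arbitrarily small expectation if we take $s$ large and then $M$ large. By \eqref{max}, $\langle\phi\rangle_r\to\bar\phi$ almost surely.

\step{Growth}

Let $|Q|$ denote Lebesgue measure. Consider a class of grid squares defined by a $G$-invariant Borel rule. Its maximal members of mass at most $s$ are disjoint. Define a transport by $F=1/(|Q||f'(y)|^2)$ if $x$ and $y$ lie in the same such square $Q$, and $F=0$ otherwise. By \eqref{mtp}, the ratio $\mu(Q)/|Q|$ for the square containing $0$ has expectation at most $1$; we count it as $0$ if there is no such square. Let $s\to\infty$ and use Fatou's lemma. Almost surely, if infinitely many $Q^j$ belong to the class, then $\mu(Q^j)/4^j$ has a finite lower limit along these squares.

First take the class of all squares. With \eqref{deep} we get $\liminf a_f(r)/r^4<\infty$. Hence there are infinitely many $j$ with
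\[
a_f(2^{j+3})\le2^{30}a_f(2^{j-3}),
\]
since otherwise $a_f(r)$ would grow at least like $r^5$. These $j$ depend on $f$ alone. We always have $D_{2^j}\subset3Q^j\subset D_{2^{j+3}}$, and $D_{2^{j-3}}\subset Q^j$ with probability at least $1/2$. So, given $f$, with probability at least $1/2$ infinitely many $Q^j$ belong to the class defined by $\mu(3Q)\le2^{30}\mu(Q)$. For these squares $a_f(2^j)\le2^{30}\mu(Q^j)$. The previous paragraph, applied to this second class, gives iii). The proposition is proved.

\step{End of the argument}

For a continuous $2$-form $\alpha$, take $\phi=\alpha(f',if')/|f'|^2$, with $\phi=0$ at critical points. Then
\[
\langle\phi\rangle_r=\langle[f(D_r)],\alpha\rangle/a_f(r).
\]
Letting $\alpha$ run through a countable dense set, we see that almost every $f$ is equidistributed. By \eqref{mean}, $\E\langle T_f,\alpha\rangle=\E\phi=\langle T,\alpha\rangle$.

Again by \eqref{mean}, $f(0)$ has law $\|T\|$. Apply \eqref{mtp} to the indicator of $f(y)\notin\supp T$. The open set $f^{-1}(X\setminus\supp T)$ almost surely has zero mass, so it is empty. This proves i).

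For a bounded Borel function $u$ on $X$, let $\bar u=\lim\langle u\circ f\rangle_r$. Its expectation is $\int u\,d\|T\|$. If $u$ is continuous, $\bar u=\int u\,d\|T_f\|$. Comparing $\one_K$ with a continuous $u$, we get
\[
\E\,\big|\overline{\one_K}-\|T_f\|(K)\big|\le2\int|\one_K-u|\,d\|T\| .
\]
The right side can be made arbitrarily small. This proves ii), and the theorem. \qed

\section{An example of infinite order}

\begin{proposition}
There are an Ahlfors current $T$ in $\PP^3$ and a compact set $K$ with $\|T\|(K)>0$, such that every entire curve with positive area in $K$ has infinite order.
\end{proposition}

By ii), no measure $\nu$ for this current is carried by curves of finite order. The construction repeats, at infinitely many scales, the chain of shrinking discs that models the concentrated case in \cite{D1}.

\step{Construction of the current}

Put $z_k=2^{-k}$ and $B_d(z)=\prod_{k=1}^d(z-z_k)/(z+z_k)$. We have $|B_d|<1$ on the right half-plane, and
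\[
\frac12\prod_{m\ge1}\Big(\frac{1-2^{-m}}{1+2^{-m}}\Big)^2\le z_k|B_d'(z_k)|\le\frac12 .
\]
So there is an absolute constant $\eta>0$ such that $\varphi_d=B_d/\eta$ has inverse branches
\[
\psi_{d,k}:D_3\to D(z_k,z_k/3),\qquad\psi_{d,k}(0)=z_k,\qquad|\psi_{d,k}'(0)|\ge2\eta z_k\qquad(1\le k\le d).
\]
Their images are disjoint and contained in $D$.

Let $n_i\ge2^i$ be integers, to be specified below, and put $d_i=n_i^2$. Start with the line $g_1(z)=(z,0,0)$ in an affine chart. Embeddings are dense among the maps $\PP^1\to\PP^3$ of a given degree. So we can choose in turn embeddings $g_{i+1}$ of degree $d_1\cdots d_i$, uniformly $\eps_i$-close to $g_i\circ\varphi_{d_i}$. We require $\eps_{i+1}\le\eps_i/2$ and $\eps_i\le(d_1\cdots d_i)^{-i}$. We also take $\eps_i$ so small that any holomorphic map $2\eps_i$-close to $g_i$ on $D_3$ is injective on $D$. For $i=1$ we ask moreover that such a map be within $1/100$ of $g_1$ in affine coordinates.

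Let $\mathbf k=(k_i)$ be a sequence with $1\le k_i\le d_i-n_i$, and write $\psi_i=\psi_{d_i,k_i}$. On $D_3$ the limit
\[
p^i_{\mathbf k}=\lim_{m\to\infty}g_{m+1}\circ\psi_m\circ\dots\circ\psi_i
\]
exists and is $2\eps_i$-close to $g_i$. It satisfies $p^i_{\mathbf k}=p^{i+1}_{\mathbf k}\circ\psi_i$. Let $K$ be the compact set $\bigcup_{\mathbf k}p^1_{\mathbf k}(\overline D)$.

Let $T$ be a limit of the normalized currents of the $g_i$. Deleting tiny discs from the spheres shows that it is an Ahlfors current. The source of $g_{i+1}$ contains $\prod_{j\le i}(d_j-n_j)$ disjoint discs whose images have area bounded below and lie within $2\eps_{i+1}$ of $K$. Since $\prod(1-1/n_j)>0$, we get $\|T\|(K)>0$.

\step{The curves through $K$}

Glue copies of $D_3$ by the maps $\psi_i$. The increasing union is simply connected. It is exhausted by discs separated by disjoint annuli of fixed modulus, so it is $\C$. We obtain univalent maps $\theta_i:D_3\to\C$ with $\theta_{i+1}\circ\psi_i=\theta_i$, normalized by $\theta_1(0)=0$ and $\theta_1'(0)=1$. The relations $F_{\mathbf k}\circ\theta_i=p^i_{\mathbf k}$ define an injective entire curve $F_{\mathbf k}$.

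Koebe's distortion theorem gives $\sup_D|\theta_{i+1}'|\le C_12^{k_i}|\theta_i'(0)|$, with $C_1$ absolute. By induction, $|\theta_i'(0)|$ is bounded in terms of $d_1,\dots,d_{i-1}$. The set $\theta_{i+1}(D(0,2z_{k_i}))$ contains $0$ and has diameter at most $4C_1|\theta_i'(0)|$. So it lies in $D_{\rho_i}$, for some $\rho_i\ge i$ depending only on $d_1,\dots,d_{i-1}$.

This set contains the disjoint sets $\theta_{i+1}(\psi_{d_i,k}(D_3))$ for $k_i<k\le d_i$, and there are at least $n_i$ of them. In each, $F_{\mathbf k}$ has a reparametrization $2\eps_1$-close to $g_1$ on $D_3$, so its first coordinate has a zero there. We now specify $n_i\ge e^{\rho_i}$. Then the first coordinate of every $F_{\mathbf k}$ is a meromorphic function of infinite order.

\step{End of the argument}

Let $f=(f_1,f_2)$ be an entire curve with positive area in $K$, where $f_1$ is the first affine coordinate. Each $p^1_{\mathbf k}(\overline D)$ lies in the graph of a holomorphic map $\gamma_{\mathbf k}:D_2\to\C^2$, and this graph is part of $F_{\mathbf k}(\C)$. Sequences with the same first $i-1$ terms give maps $\gamma_{\mathbf k}$ within $O(\eps_i)$ of each other.

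Choose a closed disc $\Delta$ such that $\Delta\cap f^{-1}(K)$ has positive measure, and such that $|f_1|<2$ and $f_2$ is finite near $\Delta$. The maps $u_{\mathbf k}=f_2-\gamma_{\mathbf k}\circ f_1$ form a compact family of holomorphic maps near $\Delta$. Suppose none vanishes identically. By Hurwitz's theorem and compactness, each has a coordinate equal on $\Delta$ to a monic polynomial of bounded degree times a function of modulus uniformly bounded below. So there are $C,\alpha>0$ such that $\{z\in\Delta:|u_{\mathbf k}(z)|\le t\}$ has measure at most $Ct^\alpha$, for all $\mathbf k$ and $t$. Then $\Delta\cap f^{-1}(K)$ has measure $O(d_1\cdots d_{i-1}\eps_i^\alpha)$. This tends to $0$, a contradiction.

Thus $f$ shares a germ of curve with some $F_{\mathbf k}$. Both maps factor through the Riemann surface $S$ obtained by maximal analytic continuation of this germ. Since $F_{\mathbf k}$ is injective, it embeds $\C$ in $S$. So $S$ is either this copy of $\C$ or a sphere, and a sphere is excluded because $F_{\mathbf k}$ is transcendental. Hence $f=F_{\mathbf k}\circ h$ with $h$ entire and nonconstant.

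If $h$ is a polynomial, $f_1$ clearly has infinite order. If not, we use the theorem of Edrei and Fuchs \cite{EF}: when $u$ is meromorphic and not of order zero, and $h$ is entire and transcendental, $u\circ h$ has infinite order. In both cases $f$ has infinite order. \qed

\end{document}
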